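\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1)} #2\par}

\title{Steady Flow past an Obstacle for the Vlasov--Poisson--Landau System at Arbitrary Reynolds Number}
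\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steady kinetic flows past a body are known to exist for the Boltzmann equation with angular cutoff at small Reynolds number. We construct them for Coulomb collisions, with any number of species and a self-consistent electric field, outside any smooth three-dimensional obstacle. The Reynolds number is arbitrary, provided the Mach number is small enough. As the Knudsen number vanishes, the flows converge along a subsequence to a Leray solution of the stationary Navier--Stokes equations with the no-slip condition. The proof uses a nonlinear $L^2$--$L^6$ splitting, in which the entropy production controls all the fluid fields.
\end{abstract}

\section{Introduction}

\subsection{Background}
This paper constructs steady flows of a collisional plasma past a body and derives the stationary Navier--Stokes equations from them. Let $K\subset\R^3$ be a bounded open set with smooth boundary such that $\Omega=\R^3\setminus\overline K$ is connected. We consider $N\ge1$ species with masses $m_s>0$, charges $e_s\ne0$ and reference densities $\bar\rho_s>0$. At Knudsen number $\e$, the distributions $F=(F_s(x,v))_{s}$ and the potential $\phi(x)$ solve
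\begin{align}
v\cdot\nabla_xF_s-\frac{e_s}{m_s}\nabla\phi\cdot\nabla_vF_s&=\frac1\e\,Q_s(F,F_s)&&\text{in }\Omega\times\R^3,\label{vl}\\
-\e^2\Delta\phi=\kappa q,\qquad q=q[F]&:=\sum_se_s\Big(\int F_s\dd v-\bar\rho_s\Big)&&\text{in }\Omega.\label{poisson}
\end{align}
The Landau operator with Coulomb interaction is
\begin{gather*}
Q_s(G,f)=\dv_v\big(A_s[G]\nabla_vf-B_s[G]f\big),\qquad a(z)=\frac{|z|^2I-z\otimes z}{|z|^3},\\
A_s[G]=\sum_t\frac{c_{st}}{m_s^2}\,a*_vG_t,\qquad B_s[G]=\sum_t\frac{c_{st}}{m_sm_t}\,(\dv a)*_vG_t,
\end{gather*}
where $c_{st}=c_{ts}>0$. The constant $\kappa\ge0$ is fixed. It measures the squared ratio of the mean free path to the Debye length. If $\sum_se_s\bar\rho_s=0$, the system describes a neutral plasma; otherwise \eqref{poisson} includes a uniform background charge. For $N=1$ and $\kappa=0$ we have $\phi=0$, and \eqref{vl} is the Landau equation.

The Maxwellians are
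\[
M_s(\rho,u,T)=\rho\Big(\frac{m_s}{2\pi T}\Big)^{3/2}e^{-m_s|v-u|^2/2T},\qquad \mu_s=M_s(\bar\rho_s,0,1),\qquad \mu_s^U=M_s(\bar\rho_s,U,1).
\]
Far from the body the plasma streams with a given velocity $U\in\R^3$:
\begin{equation}\label{far}
F_s(x,\cdot)\to\mu_s^U,\qquad\phi(x)\to0\qquad\text{as }|x|\to\infty .
\end{equation}
Up to fixed factors, $|U|$ is the Mach number and $\Rey:=|U|/\e$ is the Reynolds number.

\subsection{Basic Notation}
Constants in $\lesssim$ depend only on $K$, $\kappa$, the parameters of the species, and any test function in $v$ that is being used. We write $\jv=(1+|v|^2)^{1/2}$ and $z=v-v_*$, and a subscript $*$ means evaluation at $v_*$. The number $\delta>0$ is always assumed to be smaller than a constant of this kind.

\begin{definition}
For an open set $O\subset\R^3$, let $\cX(O)$ be the set of continuous functions $f$ on $\overline O\times\R^3$ that are bounded by some Gaussian in $v$ and satisfy $\nabla_vf\in L^2_{\rm loc}(\overline O\times\R^3)$. We call $F$ \emph{admissible} if
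\[
F_s\ge0,\qquad|F_s-\mu_s|\le\delta\sqrt{\mu_s}\qquad\text{for all }s.
\]
For such $F$ we put $\rho_s=\int F_s\dd v$, and we let $u,T$ be the velocity and temperature of the first species:
\[
\rho_1u=\int vF_1\dd v,\qquad3\rho_1T=m_1\int|v-u|^2F_1\dd v .
\]
Thus $|\rho_s-\bar\rho_s|+|u|+|T-1|\lesssim\delta$. We abbreviate $M_s=M_s(\rho_s,u,T)$ and $h_s=\sqrt{F_s}$. The entropy production is
\[
D=\frac12\sum_{s,t}c_{st}\iint a(z)Z_{st}\cdot Z_{st}\dd v\dd v_*,\qquad Z_{st}=\frac{2}{m_s}h_{t*}\nabla_v h_s-\frac2{m_t}h_s(\nabla_v h_t)_* .
\]
\end{definition}

\subsection{Boundary condition}
Let $n$ be the unit normal pointing out of the plasma. The body is at rest, has temperature $1$ and reflects each species diffusely, and the potential satisfies the Neumann condition:
\begin{equation}\label{bc}
F_s=\sigma_s[F_s]\,\mu_s\ \text{ for }v\cdot n<0,\qquad\partial_n\phi=0,\qquad\text{where }\ \sigma_s[f]=\frac{\int f\,(v\cdot n)_+\dd v}{\int\mu_s\,(v\cdot n)_+\dd v}.
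\end{equation}
A \emph{solution} is a pair with $F_s\in\cX$ and $\phi\in W^{1,\infty}$. The kinetic equation holds in distributions and its boundary condition holds pointwise. The problem for $\phi$ is understood in the usual weak sense.

\subsection{Main result}

\begin{theorem}[Existence]\label{main}
For every sufficiently small $\delta>0$ there is $C_0$ with the following property. If $0<\e\le1$ and
\begin{equation}\label{cond}
|U|\le e^{-C_0(1+\Rey)},
\end{equation}
then \eqref{vl}--\eqref{bc} has an admissible solution, and the limit in \eqref{far} is uniform in $v$. Moreover $\sum_s\|F_s-\mu_s^U\|_{L^1_v}+|\phi|\le g_1+g_2$ in $\Omega$, where
\begin{equation}\label{mainest}
\frac1\e\Big(\int_\Omega D\dd x\Big)^{1/2}+\|g_1\|_{L^6(\Omega)}+\frac1\e\|g_2\|_{L^2(\Omega)}\le|U|\,e^{C_0(1+\Rey)} .
\end{equation}
\end{theorem}

\begin{theorem}[Navier--Stokes limit]\label{limit}
Let $u_\infty\in\R^3$ be arbitrary and $U=\e u_\infty$, so that \eqref{cond} holds for small $\e$. Let $F^\e$ be the solutions constructed in Theorem \ref{main}. Every sequence $\e\to0$ has a subsequence along which
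\[
\frac1\e\int vF_s^\e\dd v\to\bar\rho_s\bu\quad\text{in }L^2_{\rm loc}(\overline\Omega)\quad\text{for all }s.
\]
Here $\nabla\bu\in L^2(\Omega)$, $\bu-u_\infty\in L^6(\Omega)$, and
\begin{equation}\label{ns}
\Big(\sum_sm_s\bar\rho_s\Big)\bu\cdot\nabla\bu+\nabla p=\nu\Delta\bu,\quad\dv\bu=0\quad\text{in }\Omega,\qquad\bu=0\quad\text{on }\partial\Omega .
\end{equation}
The constant $\nu>0$ is the Chapman--Enskog viscosity, given by \eqref{nu} below.
\end{theorem}

\begin{remark}
For fixed $\e$, condition \eqref{cond} holds for all small $U$. As $\e\to0$ it allows Reynolds numbers up to a multiple of $\log(1/\e)$. The obstacle need not be convex or connected.
\end{remark}

\begin{remark}
No solution of \eqref{ns} enters the construction, so we need no smallness or nondegeneracy assumption on the fluid flow. We do not prove uniqueness, and we do not claim that every solution of \eqref{ns} is a limit. The Mach number has to be small.
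\end{remark}

\subsection{Mathematical difficulty}\label{diff}
The known constructions of exterior kinetic flows treat the quadratic collision term as a perturbation of a linear problem, and this requires a small Reynolds number. For Coulomb collisions there are further obstacles. The linearized operator has no spectral gap, the quadratic term contains second derivatives in $v$, and the $L^\infty$ estimates along characteristics are not available.

We use the $H$-theorem for the full equation in the way that Leray used the energy identity. Its source term is cubic in the velocity, so we must control the velocity by the entropy production alone. There is no Poincar\'e inequality in $\Omega$, and the estimate must be nonlinear and uniform in $\e$.

From here until the proof of Theorem \ref{limit}, we measure length in mean free paths. Fix $L_0$ with $K\subset\{|x|<L_0-2\}$. For $L\ge L_0/\e$ put
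\[
\cO=\e^{-1}\Omega,\qquad\Sigma=\partial\cO,\qquad\cO_L=\cO\cap\{|x|<L\},\qquad\Sigma_L=\{|x|=L\}.
\]
Since $\e\le1$, the boundary of $\cO_L$ has charts of a fixed size with uniformly bounded derivatives. For $\kappa'\in[0,\kappa]$ we consider the truncated problem
\begin{equation}\label{trunc}
\left\{\begin{aligned}
&v\cdot\nabla_xF_s-\frac{e_s}{m_s}\nabla\phi\cdot\nabla_vF_s=Q_s(F,F_s),\qquad-\Delta\phi=\kappa'q&&\text{in }\cO_L,\\
&F_s=F_s^b\quad\text{for }v\cdot n<0&&\text{on }\Sigma\cup\Sigma_L,\\
&\partial_n\phi=0\ \text{ on }\Sigma,\qquad\phi=0\ \text{ on }\Sigma_L,
\end{aligned}\right.
\end{equation}
where $F_s^b=\sigma_s[F_s]\mu_s$ on $\Sigma$ and $F_s^b=\mu_s^U$ on $\Sigma_L$. Let
\[
\mathsf H(f|g)=f\log(f/g)-f+g\ge(\sqrt f-\sqrt g)^2 .
\]
The total entropy production is
\[
\cD=\int_{\cO_L}D\dd x+\sum_s\int_{\Sigma\cup\Sigma_L}\int\mathsf H(F_s|F_s^b)\,(v\cdot n)_+\dd v\dd S .
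\]
For $|x|>L$ we set $F_s=\mu_s^U$ and $\phi=0$. Inside the obstacle we set $u=0$, $T=1$ and $D=0$; the densities are not extended there. For $O=\R^3$ or $O=\cO$ define
\[
[g]_O^2=\iint_{x,y\in O,\ |x-y|<r}|g(x)-g(y)|^2\dd x\dd y,
\]
where $r\in(0,1)$ is a small constant that depends only on $K$.

\begin{theorem}[$L^2$--$L^6$ splitting]\label{split}
Let $|U|\le\delta$. Every admissible solution of \eqref{trunc} satisfies
\begin{equation}\label{splitest}
[u]_{\R^3}+[T]_{\R^3}+\sum_s[\rho_s]_\cO+\|\nabla\phi\|_{L^2}+\sqrt{\kappa'}\,\|q\|_{L^2}\lesssim\sqrt\cD,
\end{equation}
uniformly in $\e$, $L$, $U$ and $\kappa'$. Moreover
\begin{equation}\label{splitF}
\sum_s\|F_s-\mu_s^U\|_{L^1_v}+|\phi|\le g_1+g_2,\qquad\|g_1\|_{L^6(\cO)}+\|g_2\|_{L^2(\cO)}\lesssim\sqrt\cD .
\end{equation}
\end{theorem}

The seminorm $[\cdot]$ is equivalent to that of $\dot H^1+L^2$, a space contained in $L^6+L^2$. We define it by differences because a map with Lipschitz constant $\delta$ then multiplies it by at most $\delta$. The nonlinear terms in the moment equations are therefore absorbed as soon as $F-\mu$ is small in $L^\infty$. This asks for a small Mach number only. The Reynolds number enters through the source term of the $H$-theorem, and there it is handled by Hopf's cutoff.

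\subsection{Historical background}
Leray \cite{Leray} constructed steady viscous flows past a three-dimensional body at every Reynolds number. We refer to \cite{Galdi} for this theory and for the cutoff of Hopf \cite{Hopf}.

For the Boltzmann equation with cutoff hard potentials, Ukai and Asano \cite{UA1,UA2} proved existence and stability of slow flows past an obstacle at fixed Knudsen number; see also \cite{UYZ}. Esposito, Guo and Marra \cite{EGM} obtained such flows for small Knudsen number, together with the Navier--Stokes limit, when the Reynolds number is small. These are the closest results to ours. Dong, Ni and Zhang \cite{DNZ} recently treated a gas at rest at infinity that is driven by a small tangential wall velocity. The steady limit in bounded domains is proved for small data in \cite{EGKM}. The time-dependent exterior problem is studied in \cite{Jung,GJ}, and the linear Vlasov--Poisson--Boltzmann system in an exterior domain in \cite{DYZ}.

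For Coulomb collisions, the theory near equilibrium is due to Guo \cite{Guo02,Guo12}. It has been extended to bounded domains in \cite{GHJO,DGO,CM,OW}. Kim and Seo \cite{KS} constructed boundary-driven steady states of finite mass close to equilibrium. We know of no earlier construction of a steady flow past an obstacle for the Landau equation, even with one species, no field and a small Reynolds number.

Several tools below come from other work. The use of an $L^6$ piece and pieces in lower Lebesgue spaces in place of the Poincar\'e inequality, after extension by zero to the obstacle, is due to Jung \cite{Jung}, who proved such a splitting for the linearized Boltzmann equation. Theorem \ref{split} is a nonlinear estimate of that type. Our lower bound for $D$ follows Desvillettes and Villani \cite{DV} and Desvillettes \cite{Des}. The wall term in $\cD$ is that of Darroz\`es and Guiraud \cite{DG}. Gaussian barriers for the Landau equation appear in \cite{CSS}. We use the boundary regularity theory of Silvestre \cite{Sil} and Zhu \cite{Zhu}, which extends the interior theory of \cite{GIMV}. The viscous stress is identified by the weak compactness method of Bardos, Golse and Levermore \cite{BGL}.

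Section \ref{s2} contains the estimates in the velocity variable, and Section \ref{s3} the $H$-theorem. In Section \ref{s4} we solve a linear problem with uniform pointwise bounds. Theorem \ref{split} is proved in Section \ref{s5}, and it is used in Section \ref{s6} to bound $\cD$. The two main theorems are proved in Section \ref{s7}.

\section{Estimation of the Collision Operator}\label{s2}
In this section $x$ is fixed and $\nabla=\nabla_v$. We show that $D$ controls the distance from $F$ to Maxwellians with a common velocity and temperature.

\begin{proposition}\label{closure}
Let $F$ be admissible, with $\int\jv^{-3}|\nabla h_s|^2\dd v<\infty$ for all $s$. Put
\[
y_s=2\nabla h_s+\frac{m_s}T(v-u)h_s .
\]
Then
\begin{equation}\label{yest}
\sum_s\int\jv^{-3}|y_s|^2\dd v\lesssim\sum_s\int A_s[F]y_s\cdot y_s\dd v\lesssim D,
\end{equation}
and for every polynomial $\psi(v)$,
\begin{equation}\label{momest}
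\|F_s-M_s\|_{L^1_v}+\Big|\int\psi(F_s-M_s)\dd v\Big|+\Big|\int\psi\,Q_s(F,F_s)\dd v\Big|\lesssim\sqrt D .
\end{equation}
\end{proposition}

The last integral is defined by integration by parts:
\begin{equation}\label{weak}
\int\psi\,Q_s(F,F_s)\dd v=-\sum_t\frac{c_{st}}{m_s}\iint h_sh_{t*}\,a(z)Z_{st}\cdot\nabla\psi\dd v\dd v_* .
\end{equation}
For a family $\psi=(\psi_s)$ put $\nabla_{st}\psi=m_s^{-1}\nabla\psi_s-m_t^{-1}(\nabla\psi_t)_*$. Symmetrization gives
\begin{equation}\label{sym}
\sum_s\int\psi_sQ_s(F,F_s)\dd v=-\frac12\sum_{s,t}c_{st}\iint h_sh_{t*}\,a(z)Z_{st}\cdot\nabla_{st}\psi\dd v\dd v_* .
\end{equation}
Since $a(z)z=0$, this vanishes for $\psi_s=m_sv_i$ and for $\psi_s=m_s|v|^2$.

\begin{lemma}\label{coef}
Let $\chi=\sum_t\sqrt{\mu_t}$. If $|g_t|\le\sqrt{\mu_t}$ for all $t$, then
\[
|A_s[g]|+|A_s[g]v\cdot v|\lesssim\jv^{-1},\qquad|B_s[g]|+|\dv A_s[g]|\lesssim\jv^{-2},\qquad|\dv B_s[g]|\lesssim\chi .
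\]
If $G$ is admissible, then $A_s[G]\gtrsim\jv^{-3}I$.
\end{lemma}

\begin{proof}
The upper bounds follow from $|a(z)|\lesssim|z|^{-1}$, $a(z)v\cdot v=a(z)v_*\cdot v_*$, $\dv a=-2z/|z|^3$ and $\dv\dv a=-8\pi\delta_0$. For the lower bound, note that $G_t\ge0$ everywhere and $G_t\gtrsim1$ on the unit ball. Moreover $a(z)\xi\cdot\xi=|z\times\xi|^2/|z|^3$, and
\[
\int_{|v_*|<1}|z\times\xi|^2\dd v_*\ge\int_{|v_*|<1}|v_*\times\xi|^2\dd v_*\gtrsim|\xi|^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{closure}]
\step{1}{Collisions within one species.}
Let $u_s,T_s$ be the velocity and temperature of $F_s$. In this step we write $h=h_s$, $\rho=\rho_s$, $w=v-u_s$ and $\vartheta=T_s/m_s$. Let $P$ be the traceless part of $\int w\otimes w\,F_s\dd v$, so that $|P|\lesssim\delta$. With $\tilde a(z)=|z|^3a(z)$ we have
\[
\tilde A:=\tilde a*F_s=\rho(|w|^2I-w\otimes w)+2\rho\vartheta I-P\gtrsim I,\qquad\dv\tilde A=-2\rho w .
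\]
Therefore
\begin{equation}\label{J}
J:=m_s\int h_*\tilde a(z)Z_{ss}\dd v_*=2\tilde A\nabla h+2\rho wh=\tilde A\Big(2\nabla h+\frac{wh}\vartheta\Big)+\frac{h}{\vartheta}Pw .
\end{equation}
Since $|\tilde aZ_{ss}|\le|z|^{5/2}(aZ_{ss}\cdot Z_{ss})^{1/2}$, the Cauchy--Schwarz inequality gives $\|\jv^{-5/2}J\|_{L^2}\lesssim\sqrt D$. Integration by parts gives
\[
\int hJ\cdot Pw\dd v=\int F_s\,\big(4\rho\,Pw\cdot w-\tilde A:P\big)\dd v=6\rho|P|^2 .
\]
Hence $|P|\lesssim\sqrt D$. By \eqref{J}, the function $y_s^0=2\nabla h_s+m_s(v-u_s)h_s/T_s$ satisfies $\|\jv^{-5/2}y_s^0\|_{L^2}\lesssim\sqrt D$.

\step{2}{Collisions between species.}
We have
\[
\frac{Z_{s1}}{h_sh_{1*}}=\frac{y_s^0}{m_sh_s}-\frac{y_{1*}^0}{m_1h_{1*}}-\frac zT-(\beta v+\beta'),\qquad\beta=\frac1{T_s}-\frac1T,\quad\beta'=\frac uT-\frac{u_s}{T_s}.
\]
Let $\Pi_z$ be the projection onto $z^\perp$. On the set $\{|v|,|v_*|<1\}$ we have $h_s,h_{1*}\gtrsim1$ and $a(z)\ge\Pi_z/2$. So the $L^2$ norm of $\Pi_z(\beta v+\beta')$ on this set is $O(\sqrt D)$. This $L^2$ norm is a norm in $(\beta,\beta')\in\R^4$. It follows that $|u_s-u|+|T_s-T|\lesssim\sqrt D$, and hence $\|\jv^{-5/2}y_s\|_{L^2}\lesssim\sqrt D$.

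Because $a(z)z=0$,
\begin{equation}\label{Zy}
a(z)Z_{st}=a(z)\Big(\frac{h_{t*}y_s}{m_s}-\frac{h_sy_{t*}}{m_t}\Big).
\end{equation}
Expanding the square in $D$, we get
\[
\sum_s\int A_s[F]y_s\cdot y_s\dd v=D+\sum_{s,t}\frac{c_{st}}{m_sm_t}\iint h_sh_{t*}\,a(z)y_s\cdot y_{t*}\dd v\dd v_* .
\]
The kernel $h_sh_{t*}\jv^{5/2}\langle v_*\rangle^{5/2}/|z|$ is bounded in $L^2(\R^6)$, so the last sum is $O(D)$. With Lemma \ref{coef} this proves \eqref{yest}.

\step{3}{Moments.}
By \eqref{yest}, the function
\[
h_sy_s=\nabla F_s+\frac{m_s}T(v-u)F_s=M_s\nabla(F_s/M_s)
\]
is $O(\sqrt D)$ in $L^1$ with any polynomial weight. The $L^1$ Poincar\'e inequality for the Gaussian measure bounds the first term of \eqref{momest}. By expansion in Hermite polynomials, we can write
\[
\psi-\frac1{\rho_s}\int\psi M_s\dd v=-\dv\Psi+\frac{m_s}T(v-u)\cdot\Psi,
\]
where $\Psi$ is a polynomial vector field whose coefficients are bounded uniformly in $(u,T)$. Then $\int\psi(F_s-M_s)\dd v=\int\Psi\cdot h_sy_s\dd v=O(\sqrt D)$. The last term of \eqref{momest} is bounded by the Cauchy--Schwarz inequality in \eqref{weak}.
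\end{proof}

\section{Entropy estimate}\label{s3}
We prove the $H$-theorem relative to a Maxwellian whose velocity joins the wall to the free stream. Repeated indices $i,j$ are summed.

\begin{proposition}\label{entropy}
Let $(F,\phi)$ be an admissible solution of \eqref{trunc}. Then $\jv^{-3/2}\nabla_vh_s\in L^2(\cO_L\times\R^3)$. If $V$ is a smooth divergence-free field with $V=0$ on $\Sigma$ and $V=U$ on $\Sigma_L$, then
\begin{equation}\label{Hthm}
\cD=-\sum_sm_s\int_{\cO_L}\int F_s\,v_j(v-V)_i\,\partial_jV_i\dd v\dd x+\int_{\cO_L}q\,V\cdot\nabla\phi\dd x .
\end{equation}
\end{proposition}

\begin{lemma}[Green's formula]\label{green}
Let $G$ be admissible, $A=A_s[G]$ and $B=B_s[G]$. Let $E(x)$ be bounded and let $S$ be bounded by a Gaussian. Suppose that $f\in\cX(\cO_L)$ solves
\[
v\cdot\nabla_xf+E\cdot\nabla_vf=Q_s(G,f)+S .
\]
Then $\jv^kA^{1/2}\nabla_vf\in L^2$ for all $k$. If $\beta\in C^{1,1}$ on the range of $f$, $\beta(0)=0$, and $\zeta$ is a polynomial in $v$ with coefficients Lipschitz in $x$, then
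\[
\int_{\partial\cO_L}\int\beta(f)\zeta\,v\cdot n=\iint\beta(f)(v\cdot\nabla_x\zeta+E\cdot\nabla_v\zeta)-(A\nabla_vf-Bf)\cdot\nabla_v(\beta'(f)\zeta)+S\beta'(f)\zeta .
\]
\end{lemma}

\begin{proof}
For Lipschitz $\zeta$ with compact support in $\cO_L\times\R^3$, the formula follows by mollifying $f$ in $x$. Since $f$ is continuous up to the boundary, a cutoff in the distance to $\partial\cO_L$ gives the formula for all Lipschitz $\zeta$ with bounded support in $v$. Take $\beta(f)=f^2$ and $\zeta=\jv^{2k}\zeta_0(v/R)^2$, where $\zeta_0$ is a cutoff function. Young's inequality and the Gaussian bound on $f$ give a bound for $\iint\zeta A\nabla_vf\cdot\nabla_vf$ that is independent of $R$. All terms in the formula are then integrable with polynomial weights, and the cutoff in $v$ can be removed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
Apply Lemma \ref{green} to $F_s$ with $\zeta=1$ and $\beta'(f)=\log(f+\theta)$, and let $\theta\downarrow0$. The integral of $A_s\nabla_vF_s\cdot\nabla_vF_s/(F_s+\theta)$ is monotone in $\theta$, and the other terms converge by dominated convergence. This gives the first claim, and
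\begin{equation}\label{e1}
\sum_s\int_{\partial\cO_L}\int(F_s\log F_s-F_s)\,v\cdot n=-\sum_s\iint\big(4A_s\nabla_vh_s\cdot\nabla_vh_s-B_s\cdot\nabla_vF_s\big)=-\int_{\cO_L}D .
\end{equation}
The last equality is obtained by expanding the square in $D$.

The current $\int vF_s\dd v$ and the field $V$ are divergence-free and tangent to $\Sigma$. Both therefore have zero total flux through $\partial\cO_L$. Since $\phi=0$ on $\Sigma_L$, both are orthogonal to $\nabla\phi$ in $L^2(\cO_L)$. Now take $\beta(f)=f$ and $\zeta=m_s|v-V|^2/2$, and sum over $s$. The collision terms cancel by \eqref{sym}. The force terms equal
\[
-\sum_se_s\int_{\cO_L}\nabla\phi\cdot\Big(\int vF_s\dd v-\rho_sV\Big)=\int_{\cO_L}q\,V\cdot\nabla\phi .
\]
Adding \eqref{e1}, we find that
\[
\int_{\cO_L}D+\sum_s\int_{\partial\cO_L}\int\mathsf H(F_s|\mu_s^{V})\,v\cdot n
\]
equals the right side of \eqref{Hthm}. On $\Sigma_L$ we have $\mu_s^V=F_s^b$. On $\Sigma$ the difference $\mathsf H(F_s|F_s^b)-\mathsf H(F_s|\mu_s)$ is a linear combination of $F_s$ and $\mu_s$, so its integral against $v\cdot n$ vanishes. Finally $\mathsf H(F_s|F_s^b)=0$ for $v\cdot n<0$.
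\end{proof}

\section{$L^\infty$ Estimate}\label{s4}
Here we solve the linear problem used in the fixed point argument. It depends on a homotopy parameter $\tau\in[0,1]^3$. The data are a continuous admissible $G$ on $\overline{\cO_L}\times\R^3$, functions $\varsigma_s\in C(\Sigma)$ and $\xi\in C(\overline{\cO_L})$, and a vector $U$, with $|\varsigma_s|,|\xi|,|U|\le\delta$. We first solve
\begin{equation}\label{linphi}
-\Delta\phi+\kappa\phi=\kappa(q[G]+\xi),\qquad\partial_n\phi=0\text{ on }\Sigma,\qquad\phi=0\text{ on }\Sigma_L .
\end{equation}
With $\chi$ from Lemma \ref{coef} and constants $\Lambda,\lambda\ge1$, put
\[
\cL_sf=v\cdot\nabla_xf-\tau_2\frac{e_s}{m_s}\nabla\phi\cdot\nabla_vf-Q_s(G,f)+\Lambda\chi f+(1-\tau_1)\lambda f .
\]
We then solve
\begin{equation}\label{lin}
\left\{\begin{aligned}
\cL_sF_s&=\Lambda\chi G_s+(1-\tau_1)\lambda\mu_s&&\text{in }\cO_L\times\R^3,\\
F_s&=(1+\tau_1\varsigma_s)\mu_s&&\text{on }\Sigma,\ v\cdot n<0,\\
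F_s&=\mu_s^{\tau_3U}&&\text{on }\Sigma_L,\ v\cdot n<0 .
\end{aligned}\right.
\end{equation}
Let $\alpha=\frac12+\frac{\min_sm_s}{4\max_sm_s}\in(\frac12,\frac34]$.

\begin{proposition}\label{linear}
There are $\Lambda,\lambda,C_1$, independent of $\delta$, such that \eqref{lin} has a unique solution $F_s=\mu_s+f_s\in\cX(\cO_L)$. It is nonnegative and has the following properties.
\begin{enumerate}
\item[(a)] $\|\phi\|_{W^{1,\infty}}\le C_1\delta$ and $|f_s|\le C_1\delta\mu_s^\alpha$. If $\tau=0$, then $F$ is admissible.
\item[(b)] $\sigma_s[f_s]$ has a modulus of continuity $\omega_0$ on $\Sigma$.
\item[(c)] If $\varsigma_s$ has modulus $\omega_0$, then for each integer $j\ge1$ the function $f_s$ has a modulus of continuity $\omega_j$ on $\overline{\cO_L}\times\{|v|\le j\}$.
\end{enumerate}
The constants and the moduli do not depend on $\e$, $L$, $\tau$, $G$, $\varsigma$, $\xi$ or $U$.
\end{proposition}

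We use the local H\"older estimate up to the boundary of Silvestre \cite[Theorem 1.2]{Sil} and Zhu \cite[Theorem 1.1 and Section 3]{Zhu}, applied to time-independent solutions. In it, a weak solution has $\nabla_vf\in L^2$ and a trace in $L^2(|v\cdot n|\dd S\dd v)$, and satisfies the equation against $C^1$ test functions that need not vanish on the spatial boundary.

\begin{lemma}[\cite{Sil,Zhu}]\label{holder}
Let $O$ be a smooth domain, and let $\mathcal B$ be the ball of radius $r_1\le1$ about $(x_0,v_0)\in\overline O\times\R^3$. Let $f$ be a weak solution in $\mathcal B\cap(O\times\R^3)$ of
\[
v\cdot\nabla_xf=\dv_v(A\nabla_vf)+b\cdot\nabla_vf+S,
\]
with measurable coefficients, $A$ symmetric, $R^{-1}I\le A\le RI$, and $|f|,|b|,|S|,|v_0|\le R$. Assume that the incoming data in $\mathcal B$, if there are any, have Lipschitz norm at most $R$. Then $f$ is H\"older continuous up to the boundary in the concentric ball of radius $r_1/2$, and it takes its incoming data. The exponent and the norm depend only on $R$, $r_1$ and the local $C^2$ bounds of $\partial O$.
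\end{lemma}

\begin{proof}[Proof of Proposition \ref{linear}]
If $\kappa=0$, then $\phi=0$. Otherwise the maximum principle gives $|\phi|\lesssim\delta$, and local $W^{2,p}$ estimates give $|\nabla\phi|\lesssim\delta$. Write $A=A_s[G]$, $B=B_s[G]$ and $g=G-\mu$.

\step{1}{Comparison and barrier.}
By Lemma \ref{coef} we may choose $\Lambda$ so that $\Lambda\chi+\frac12\dv B\ge\chi$. Suppose that $f\in\cX(\cO_L)$, that $\cL_sf$ is nonpositive and bounded by a Gaussian, and that $f\le0$ on the incoming boundary. Lemma \ref{green} with $\beta(f)=f_+^2$ gives $\iint\chi f_+^2\le0$, so $f\le0$. This comparison principle yields uniqueness and $F_s\ge0$.

Let $W=(\mu_se^{-\tau_2e_s\phi})^\alpha$. It is comparable to $\mu_s^\alpha$, and the first two terms of $\cL_sW$ cancel. From $a(z)v_*=a(z)v$ we get $B_s[\mu]=-m_sA_s[\mu]v$. Hence $Q_s(\mu,\mu_s)=0$, and
\[
-Q_s(\mu,W)=(1-\alpha)\big(\alpha m_s^2A_s[\mu]v\cdot v+\dv B_s[\mu]\big)W .
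\]
By Lemma \ref{coef} we have $A_s[\mu]v\cdot v\gtrsim|v|^2\jv^{-3}$ and $|Q_s(g,W)|\lesssim\delta\jv^{-1}W$. After increasing $\Lambda$, we obtain for small $\delta$
\begin{equation}\label{barrier}
\cL_sW\ge\big(c\jv^{-1}+(1-\tau_1)\lambda\big)W,\qquad c>0 .
\end{equation}
The equation for $f_s$ is
\[
\cL_sf_s=S:=Q_s(g,\mu_s)+\Lambda\chi g_s-\tau_2e_s\,v\cdot\nabla\phi\,\mu_s .
\]
The choice of $\alpha$ gives $|S|\lesssim\delta\jv^{-1}\mu_s^\alpha$, and the incoming data $f^{\rm in}$ satisfy $|f^{\rm in}|\lesssim\delta\mu_s^\alpha$. So for a large $C$, independent of $\lambda$, the function $\overline W=C\delta W$ satisfies $\cL_s\overline W\ge|S|$ and $\overline W\ge|f^{\rm in}|$. If $\tau=0$, then $f^{\rm in}=0$, and $\lambda^{-1}\overline W$ has the same properties. Fixing $\lambda$ large, we obtain (a) for any solution in $\cX(\cO_L)$.

\step{2}{Existence for Lipschitz $\varsigma$.}
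For $\theta>0$ consider the functions in $H^1(\cO_L\times\{|v|<1/\theta\})$ that vanish on $|v|=1/\theta$. On this space we solve
\[
\mathfrak a(f,\zeta):=\theta\iint\nabla_xf\cdot\nabla_x\zeta+\iint\zeta\,\cL_sf+\int_{\partial\cO_L}\int f\zeta\,(v\cdot n)_-=\iint S\zeta+\int_{\partial\cO_L}\int f^{\rm in}\zeta\,(v\cdot n)_- ,
\]
where the term $Q_s(G,f)$ is integrated by parts in $v$. We have
\[
\mathfrak a(f,f)\ge\iint\big(\theta|\nabla_xf|^2+A\nabla_vf\cdot\nabla_vf+\chi f^2\big)+\frac12\int_{\partial\cO_L}\int f^2|v\cdot n| .
\]
The Lax--Milgram theorem gives a solution $f^\theta$. Since $S^2/\chi$ is integrable, $\mathfrak a(f^\theta,f^\theta)$ is bounded uniformly in $\theta$. Testing with $(\pm f^\theta-\overline W)_+$ gives
\[
\iint\chi\,(\pm f^\theta-\overline W)_+^2\le\theta\iint|\nabla_x\overline W|^2 .
\]
Take weak limits of $f^\theta$ and of its outgoing trace as $\theta\to0$. We obtain a weak solution $f_s$ with incoming data $f^{\rm in}$ and $|f_s|\le\overline W$. By Lemma \ref{holder} it belongs to $\cX(\cO_L)$.

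\step{3}{Continuous $\varsigma$ and the moduli.}
By \eqref{barrier}, changing $\varsigma_s$ by $\eta$ in the supremum norm changes $f_s$ by $O(\eta\mu_s^\alpha)$. Lemma \ref{green} bounds $\nabla_vf_s$ in $L^2_{\rm loc}$. Existence for continuous $\varsigma$ follows by approximation.

Let $x_0\in\Sigma$, $v_0\cdot n(x_0)\ge\eta$ and $|v_0|\le1/\eta$. A ball about $(x_0,v_0)$, whose radius depends only on $\eta$, contains no incoming boundary point. Lemma \ref{holder} then gives a modulus of continuity for $f_s$ near this point that does not depend on $\varsigma$. By (a), the remaining velocities contribute $O(\eta)$ to $\sigma_s[f_s]$. This proves (b).

Finally, a function with modulus $\omega_0$ and values in $[-\delta,\delta]$ lies within $\eta$ of a function with values in $[-\delta,\delta]$ whose Lipschitz constant depends only on $\eta$ and $\omega_0$. Lemma \ref{holder} applies uniformly to the corresponding solution, which differs from $f_s$ by $O(\eta)$. This proves (c).
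\end{proof}

\section{$L^2$--$L^6$ Splitting}\label{s5}
This section proves Theorem \ref{split}. We begin with the properties of the seminorm. Let $d$ be the distance to $\Sigma$, and let $H^{-1}(O)$ be the dual of $H^1_0(O)$ with the full $H^1$ norm.

\begin{lemma}\label{semi}
Let $O=\R^3$ or $O=\cO$. Let $g$ be bounded on $O$ and equal to a constant $g_\infty$ for $|x|>L$. The following statements hold uniformly in $\e$ and $L$.
\begin{enumerate}
\item[(i)] $g-g_\infty=g_1+g_2$, where $g_1=0$ for $|x|\ge L$ and $\|\nabla g_1\|_{L^2}+\|g_1\|_{L^6}+\|g_2\|_{L^2}\lesssim[g]_O$.
\item[(ii)] $[g]_O\lesssim\|\nabla g\|_{H^{-1}(O)}\lesssim[g]_O$. In particular $[g]_O\lesssim\|\nabla g\|_{L^2(O)}$.
\item[(iii)] If $g$ is a vector field on $\R^3$, then $[g]_{\R^3}\lesssim\|\nabla g+\nabla g^{\top}-\frac23(\dv g)I\|_{H^{-1}(\R^3)}$.
\item[(iv)] If $O=\R^3$ and $g=0$ in the obstacle, then $\displaystyle\int_{\cO\cap\{d<r/\e\}}\frac{|g|^2}{(1+d)^2}\dd x\lesssim[g]_{\R^3}^2$.
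\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $g_\infty=0$. Let $\varrho\ge0$ be smooth, supported in $\{|x|<r\}$ and positive near $0$. Put
\[
\tilde g(x)=\int_O\varrho(x-y)g(y)\dd y\Big/\int_O\varrho(x-y)\dd y .
\]
The denominator is bounded below on $O$. Hence $|g-\tilde g|+|\nabla\tilde g|$ is bounded at $x$ by a multiple of $\int_{O\cap\{|y-x|<r\}}|g(y)-g(x)|\dd y$, so its $L^2$ norm is $\lesssim[g]_O$. Since $g=0$ for $|x|>L$, the $L^2$ norm of $g$ on $\{|x|>L-r/2\}$ is also $\lesssim[g]_O$. The same then holds for $\tilde g$. Let $g_1$ be the product of $\tilde g$ with a cutoff that equals $1$ for $|x|<L-r/2$ and $0$ for $|x|\ge L$. The $L^6$ bound is Sobolev's inequality for functions of bounded support in $\overline O$ \cite[Chapter II]{Galdi}, whose constant is invariant under dilations.

(ii) The second inequality follows from (i). For the first, take $r$ small. Then $O$ is covered by open sets $O_j\subset O$ with bounded overlap, such that any two points of $O$ at distance less than $r$ lie in a common $O_j$. We can take each $O_j$ to be an interior ball, or the intersection of $O$ with a ball centered on $\Sigma$, of radius comparable to $r$. These sets are star-shaped with respect to balls of comparable radius. Bogovski\u{\i}'s solution of the divergence equation \cite[Section III.3]{Galdi} therefore gives
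\[
\inf_{c\in\R}\|g-c\|_{L^2(O_j)}\lesssim\|\nabla g\|_{H^{-1}(O_j)}
\]
with a uniform constant. By bounded overlap, $\sum_j\|\nabla g\|_{H^{-1}(O_j)}^2\lesssim\|\nabla g\|^2_{H^{-1}(O)}$. Summing the squares proves the claim.

(iii) Use (ii), Plancherel's theorem and the identity
\[
\big|k\otimes b+b\otimes k-\tfrac23(k\cdot b)I\big|^2=2|k|^2|b|^2+\tfrac23|k\cdot b|^2 .
\]

(iv) For small $r$, normal coordinates on $\{d<r/\e\}$ have Jacobian comparable to $1$. Let $t$ be the signed distance to $\Sigma$, positive in $\cO$. Let $\tilde g$ be the average of $g$ defined in (i). On each normal line, Hardy's inequality and the trace inequality give
\[
\int_0^{r/\e}\frac{|\tilde g|^2}{(1+t)^2}\dd t\lesssim\int_{-r}^{r/\e}|\partial_t\tilde g|^2\dd t+\int_{-r}^0|\tilde g|^2\dd t .
\]
For $t<0$ we have $\tilde g=\tilde g-g$. Integrate over $\Sigma$ and use the $L^2$ bounds for $\nabla\tilde g$ and $g-\tilde g$.
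\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Put
\[
Y=[u]_{\R^3}+[T]_{\R^3}+\sum_s[\rho_s]_\cO+\|\nabla\phi\|_{L^2}.
\]
This is finite, since all fields are bounded and are constant for $|x|>L$.

Let $\cN$ denote any polynomial in $(\rho,u,T)$ that vanishes whenever $(u,T)=(0,1)$ and whose gradient vanishes at $(\bar\rho,0,1)$. Its gradient is $O(\delta)$ on the range of our fields. We extend $\cN(\rho,u,T)$ by zero to the obstacle. Then
\begin{equation}\label{N}
\|\nabla\cN\|_{H^{-1}(\R^3)}\lesssim[\cN]_{\R^3}\lesssim\delta Y .
\end{equation}
For two points of $\cO$, the required difference estimate is the mean value theorem. If $x\in\cO$ and $y$ is in the obstacle, we compare $(\rho,u,T)(x)$ with $(\rho(x),0,1)$ and obtain $|\cN(x)|\lesssim\delta(|u(x)-u(y)|+|T(x)-T(y)|)$.

For a polynomial $\psi(v)$, Lemma \ref{green} gives the following identity in distributions on $\R^3$:
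\begin{equation}\label{moment}
\begin{aligned}
\dv\Big(\mathbf 1_\cO\int v\psi F_s\dd v\Big)={}&\mathbf 1_{\cO_L}\Big(\int\psi Q_s(F,F_s)\dd v-\frac{e_s}{m_s}\nabla\phi\cdot\int F_s\nabla\psi\dd v\Big)\\
&-\Big(\int\psi F_s\,v\cdot n\dd v\Big)\mathrm dS_\Sigma-\Big(\int\psi(F_s-F_s^b)\,v\cdot n\dd v\Big)\mathrm dS_{\Sigma_L}.
\end{aligned}
\end{equation}
By Proposition \ref{closure}, the collision term is $O(\sqrt\cD)$ in $L^2$, and $F_s$ may be replaced by $M_s$ in the flux with an error $O(\sqrt\cD)$ in $L^2$. On the boundary, the Cauchy--Schwarz inequality gives
\[
\Big\|\int\psi(F_s-F_s^b)\,v\cdot n\dd v\Big\|_{L^2(\Sigma\cup\Sigma_L)}\lesssim\sqrt\cD .
\]
The trace map $H^1(\R^3)\to L^2(\Sigma\cup\Sigma_L)$ is bounded uniformly in $\e$ and $L$. So a surface measure with this density is $O(\sqrt\cD)$ in $H^{-1}(\R^3)$.

\step{1}{Estimate of $u$ and $T$.}
Take $s=1$ and let $\psi$ be one of
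\[
\psi_{ij}=v_iv_j-\tfrac13|v|^2\delta_{ij},\qquad\psi_i=v_i(m_1|v|^2-5).
\]
These satisfy $\int v\psi\mu_1\dd v=0$. Hence $F_1$ may be replaced by $F_1-F_1^b$ in the term on $\Sigma$. They also satisfy $\int\mu_1\nabla\psi\dd v=0$, so the force term is $O(\delta|\nabla\phi|)$. The Gaussian moments are
\begin{align*}
\mathbf 1_\cO\int v_k\psi_{ij}M_1\dd v&=\frac{\bar\rho_1}{m_1}\Big(u_i\delta_{jk}+u_j\delta_{ik}-\frac23u_k\delta_{ij}\Big)+\cN,\\
\mathbf 1_\cO\int v_k\psi_iM_1\dd v&=\frac{5\bar\rho_1}{m_1}(T-1)\delta_{ik}+\cN .
\end{align*}
These identities hold on all of $\R^3$, because both sides vanish in the obstacle. From \eqref{N}, \eqref{moment} and Lemma \ref{semi} (ii), (iii) we conclude that
\begin{equation}\label{uT}
[u]_{\R^3}+[T]_{\R^3}\lesssim\sqrt\cD+\delta Y .
\end{equation}

\step{2}{Estimate of the electrochemical potentials.}
Put $\pi_s=\rho_s-\bar\rho_s+e_s\bar\rho_s\phi$. Take $\psi=m_sv_i$ in \eqref{moment} and restrict to the open set $\cO$, so that the term on $\Sigma$ disappears. We have
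\[
m_s\int v\otimes v\,M_s\dd v=\big(\rho_s+\bar\rho_s(T-1)\big)I+\cN,\qquad e_s\rho_s\nabla\phi=e_s\bar\rho_s\nabla\phi+O(\delta|\nabla\phi|).
\]
Hence $\|\nabla\pi_s+\bar\rho_s\nabla T\|_{H^{-1}(\cO)}\lesssim\sqrt\cD+\delta Y$. By \eqref{uT} and Lemma \ref{semi} (ii),
\begin{equation}\label{pi}
[\pi_s]_\cO\lesssim\sqrt\cD+\delta Y .
\end{equation}

\step{3}{Estimate of the field and the densities.}
Let $k=\sum_se_s^2\bar\rho_s>0$. Then $q+k\phi=\sum_se_s\pi_s$, and this vanishes for $|x|>L$. Write $k^{-1}\sum_se_s\pi_s=g_1+g_2$ as in Lemma \ref{semi} (i). The Poisson equation becomes
\[
-\Delta\phi+\kappa'k(\phi-g_1)=\kappa'kg_2 .
\]
We test it with $\phi-g_1$, which vanishes on $\Sigma_L$. This gives
\[
\|\nabla\phi\|_{L^2}^2+\kappa'k\|\phi-g_1\|_{L^2}^2\le\|\nabla g_1\|_{L^2}^2+\kappa'k\|g_2\|_{L^2}^2 .
\]
Since $q=k(g_1-\phi+g_2)$, estimate \eqref{pi} yields
\[
\|\nabla\phi\|_{L^2}+\sqrt{\kappa'}\|q\|_{L^2}\lesssim\sqrt\cD+\delta Y .
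\]
Also $[\rho_s]_\cO\lesssim[\pi_s]_\cO+\|\nabla\phi\|_{L^2}$. Altogether $Y\lesssim\sqrt\cD+\delta Y$, and \eqref{splitest} follows for small $\delta$.

Finally, \eqref{momest} gives
\[
\|F_s-\mu_s^U\|_{L^1_v}\lesssim\sqrt D+|\rho_s-\bar\rho_s|+|u-U|+|T-1| .
\]
Applying Lemma \ref{semi} (i) to these fields and to $\phi$, we obtain \eqref{splitF}.
\end{proof}

\section{Nonlinear Estimate}\label{s6}
We now bound the right side of \eqref{Hthm}.

\begin{proposition}\label{apriori}
There is $C_2$ such that, if $|U|\le\min\{\delta,e^{-C_2(1+\Rey)}\}$, every admissible solution of \eqref{trunc} with $\kappa'=\kappa$ satisfies
\[
\cD\le\e^{-1}|U|^2e^{C_2(1+\Rey)}\le|U|\,e^{(C_2+1)(1+\Rey)} .
\]
\end{proposition}

\begin{lemma}[Hopf's cutoff]\label{hopf}
For each $\eta\in(0,1]$ there is a smooth divergence-free field $V$ on $\R^3$ that vanishes near the closed obstacle, equals $U$ on $\cO\cap\{d\ge r/\e\}$, and satisfies
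\[
|V|\lesssim|U|e^{2/\eta},\qquad(1+d)^2|\nabla V|\lesssim\eta\,\Rey+|U|e^{2/\eta},\qquad\|\nabla V\|_{L^2}^2\lesssim\e^{-1}|U|^2e^{4/\eta}.
\]
\end{lemma}

\begin{proof}
In the original variables, let $d_0$ be the distance to $K$. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,-1]$ and $\zeta=1$ on $[0,\infty)$. Put
\[
V_0=\operatorname{curl}\Big(\zeta\big(\eta\log(d_0/r)\big)\,\frac{U\times x}2\Big).
\]
Its gradient is supported in $\{re^{-1/\eta}\le d_0\le r\}$. There we have $|\nabla V_0|\lesssim\eta|U|d_0^{-2}$ and $|V_0|+|\nabla V_0|\lesssim|U|e^{2/\eta}$. Take $V(x)=V_0(\e x)$. Then $d^2|\nabla V|\lesssim\eta|U|/\e$, and the other bounds follow by scaling.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Use this field $V$ in \eqref{Hthm}, with $\eta=\eta_0/(1+\Rey)$. Put $\gamma=\eta\,\Rey+|U|e^{2/\eta}$. We can make $\gamma$ as small as we wish by choosing first $\eta_0$ small and then $C_2$ large. In particular $|V|\le1$. By \eqref{momest},
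\[
\int F_s\,v_j(v-V)_i\dd v=\rho_su_j(u-V)_i+\frac{\rho_sT}{m_s}\delta_{ij}+O(\sqrt D).
\]
The pressure term does not contribute, because $\dv V=0$. The field term in \eqref{Hthm} vanishes if $\kappa=0$. If $\kappa>0$, it is $O(\gamma\cD)$ by \eqref{splitest}. With $\tilde u=u-V$ we obtain
\[
\cD\lesssim\int|\tilde u|^2|\nabla V|+\int|\tilde u||V||\nabla V|+\|\nabla V\|_{L^2}\sqrt\cD+\gamma\cD .
\]
The field $\tilde u$ vanishes in the obstacle, and Theorem \ref{split} gives $[\tilde u]_{\R^3}\lesssim\sqrt\cD+\|\nabla V\|_{L^2}$. On the support of $\nabla V$ we have $d\le r/\e$, so $(1+d)|V|\lesssim\Rey\,e^{2/\eta}$ there. Lemma \ref{semi} (iv) now gives
\[
\cD\lesssim\gamma\big(\cD+\|\nabla V\|_{L^2}^2\big)+\big(1+\Rey\,e^{2/\eta}\big)\|\nabla V\|_{L^2}\big(\sqrt\cD+\|\nabla V\|_{L^2}\big).
\]
For small $\gamma$, Young's inequality yields
\[
\cD\lesssim\big(1+\Rey\,e^{2/\eta}\big)^2\,\e^{-1}|U|^2e^{4/\eta}.
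\]
This is the first bound, after increasing $C_2$. The second follows from $\e^{-1}|U|^2=|U|\,\Rey$.
\end{proof}

\section{Results}\label{s7}
We now prove the two main theorems. We use Browder's continuation theorem \cite{Browder}: if $\mathcal C$ is a nonempty compact convex subset of a Banach space and $\Phi:[0,1]\times\mathcal C\to\mathcal C$ is continuous, then $\{(t,X):\Phi(t,X)=X\}$ has a connected subset that meets both $t=0$ and $t=1$.

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\delta$. We take $C_0\ge C_2$ so large that \eqref{cond} implies $|U|\le\delta$.

\step{1}{The fixed point map.}
Let $\mathcal C$ be the set of pairs $(f,\phi)$ on $\overline{\cO_L}$ that satisfy the two bounds in Proposition \ref{linear} (a) and have the moduli $\omega_0,\omega_j$ of (b) and (c). We give it the norm
\[
\|(f,\phi)\|=\max_s\max\big\{\|f_s/\sqrt{\mu_s}\|_{L^\infty},\ \|\sigma_s[f_s]\|_{L^\infty(\Sigma)},\ \|\phi\|_{L^\infty}\big\}.
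\]
The set $\mathcal C$ is convex. It is compact by the Arzel\`a--Ascoli theorem, since $\alpha>\frac12$. The same bounds and moduli give a number $m_0>0$, independent of $\e$, $L$ and $U$, such that on $\mathcal C$
\begin{equation}\label{small}
\sup_{x_0}\int_{\cO_L\cap\{|x-x_0|<1\}}\Big(\sum_s\|f_s\|_{L^1_v}+|\phi|\Big)\dd x\le m_0\quad\Longrightarrow\quad\|(f,\phi)\|\le\frac\delta2 .
\end{equation}
Indeed, large velocities are handled by $|f_s|\le C_1\delta\mu_s^\alpha$, and bounded velocities by equicontinuity.

Given $(g,\varphi)\in\mathcal C$, let $G_s$ be the truncation of $\mu_s+g_s$ to the interval $[(\mu_s-\delta\sqrt{\mu_s})_+,\ \mu_s+\delta\sqrt{\mu_s}]$. Let $\varsigma_s$ and $\xi$ be the truncations of $\sigma_s[g_s]$ and $\varphi$ to $[-\delta,\delta]$. Define $\Phi(\tau,g,\varphi)=(f,\phi)$ by \eqref{linphi} and \eqref{lin}. By Proposition \ref{linear}, $\Phi$ takes values in $\mathcal C$.

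The map $\Phi$ is continuous. If the inputs converge, then the coefficients in \eqref{lin} converge locally uniformly. The outputs stay in $\mathcal C$, with $\nabla_vf$ bounded in $L^2_{\rm loc}$. So every limit point of the outputs is the unique solution of the limiting problem.

We let $\tau$ run along the polygonal path
\[
(0,0,0)\to(1,0,0)\to(1,1,0)\to(1,1,1).
\]

\step{2}{A fixed point of norm at most $\delta$ has norm at most $\delta/2$.}
At such a fixed point $F=\mu+f$ is nonnegative, so no truncation is active. The terms containing $\Lambda$ cancel, and $-\Delta\phi=\kappa q$.

Suppose first that $\tau_1<1$, so that $\tau_2=\tau_3=0$. The computation of Proposition \ref{entropy} with $V=0$ gives
\begin{equation}\label{first}
\int_{\cO_L}D+(1-\tau_1)\lambda\sum_s\iint(F_s-\mu_s)\log\frac{F_s}{\mu_s}+\sum_s\int_{\partial\cO_L}\int\mathsf H(F_s|\mu_s)\,v\cdot n=0 .
\end{equation}
The new integrand is the monotone limit of $(F_s-\mu_s)\log\frac{F_s+\theta}{\mu_s+\theta}$. The boundary term is nonnegative on $\Sigma_L$. On $\Sigma$, write $\sigma=\sigma_s[F_s]$. By Jensen's inequality the boundary term there is at least
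\[
\big(\mathsf H(\sigma|1)-\mathsf H(1+\tau_1(\sigma-1)|1)\big)\int\mu_s(v\cdot n)_+\dd v\ge0 .
\]
Hence $F=\mu$. Then $q=0$ and $\phi=0$.

On the second segment, $(F,\tau_2\phi)$ solves \eqref{trunc} with $U=0$ and $\kappa'=\tau_2\kappa$. Proposition \ref{entropy} with $V=0$ gives $\cD=0$, and \eqref{splitF} gives $F=\mu$. Again $\phi=0$.

On the third segment, $(F,\phi)$ solves \eqref{trunc} with $\kappa'=\kappa$ and velocity $\tau_3U$, which also satisfies \eqref{cond}. By \eqref{splitF}, the supremum in \eqref{small} is $\lesssim\sqrt\cD+|U|$. By Proposition \ref{apriori} and \eqref{cond}, it is at most $m_0$ if $C_0$ is large. This proves the claim.

\step{3}{Solution of the truncated problem.}
At $\tau=0$ the only fixed point is $(0,0)$. Indeed, $F$ is then admissible by Proposition \ref{linear} (a), so $G=F$. Neither $\varsigma$ nor $\phi$ appears in \eqref{lin}, so \eqref{first} holds and $F=\mu$. Then $-\Delta\phi+\kappa(\phi-\xi)=0$, where $\phi(\phi-\xi)\ge0$. Testing with $\phi$ gives $\phi=0$.

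Browder's theorem gives a connected set of fixed points that joins the two ends of the path. The norm is continuous on this set and vanishes at $\tau=0$. By Step 2 it takes no value in $(\delta/2,\delta]$. So it is at most $\delta/2$ at $\tau=(1,1,1)$. We have found an admissible solution $(F^L,\phi^L)$ of \eqref{trunc} with $\kappa'=\kappa$.

\step{4}{The limit $L\to\infty$.}
The bounds that define $\mathcal C$ do not depend on $L$. Along a subsequence, $(F^L,\phi^L)$ therefore converges locally uniformly to a pair $(F,\phi)$ with the same bounds, and $F$ is admissible. By \eqref{yest} and Proposition \ref{apriori}, $\nabla_v\sqrt{F_s^L}$ is bounded in $L^2_{\rm loc}(\overline\cO\times\R^3)$, so it converges weakly. The coefficients $A_s[F^L]$ and $B_s[F^L]$ converge locally uniformly, and $\nabla\phi^L$ converges weakly. Thus $(F,\phi)$ solves the equations in $\cO$ and satisfies \eqref{bc}.

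By weak lower semicontinuity, the bound for $\int D\dd x$ passes to the limit. So do \eqref{splitest}, \eqref{splitF} and the decomposition of $u$ in Lemma \ref{semi} (i), with $\cD$ replaced by $\e^{-1}|U|^2e^{C_2(1+\Rey)}$. The function $\sum_s\|F_s-\mu_s^U\|_{L^1_v}+|\phi|$ is uniformly continuous and belongs to $L^6+L^2$, so it tends to zero at infinity. Equicontinuity and the Gaussian bound make the convergence of $F_s$ uniform in $v$.

Returning to the original variables multiplies integrals in $x$ by $\e^3$. This gives \eqref{mainest}.
\end{proof}

Before the second proof we define the viscosity. For families $\ell,\psi\in C_c^\infty(\R^3)^N$ and a traceless symmetric matrix $H$, put
\begin{align*}
\cE(\ell,\psi)&=\frac12\sum_{s,t}c_{st}\iint\mu_s\mu_{t*}\,a(z)\nabla_{st}\ell\cdot\nabla_{st}\psi\dd v\dd v_*,\\
\Gamma_H(\psi)&=\sum_s\int\mu_s\nabla\psi_s\cdot Hv\dd v=\sum_sm_s\int\mu_s\psi_s\,Hv\cdot v\dd v .
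\end{align*}
Let $\mathcal H$ be the Hilbert space obtained by completion with respect to $\cE$. A Gaussian integration gives
\[
\int\mu_{s*}|z|^3a(z)Hz\dd v_*=\bar\rho_s\Big(|v|^2Hv-(Hv\cdot v)v+\frac3{m_s}Hv\Big).
\]
The field $|v|^2Hv-(Hv\cdot v)v$ is orthogonal to $v$ and has divergence $-3Hv\cdot v$. Hence
\[
\iint\mu_s\mu_{s*}|z|^3a(z)\big(\nabla\psi_s-(\nabla\psi_s)_*\big)\cdot Hz\dd v\dd v_*=\frac{12\bar\rho_s}{m_s}\int\mu_s\nabla\psi_s\cdot Hv\dd v .
\]
By the Cauchy--Schwarz inequality, $\Gamma_H$ is continuous on $\mathcal H$. So $\Gamma_H=\cE(\ell_H,\cdot)$ for some $\ell_H\in\mathcal H$, which is nonzero if $H\ne0$. The form $\cE(\ell_H,\ell_{H'})$ is invariant under rotations, and the rotation group acts irreducibly on traceless symmetric matrices. Therefore there is $\nu>0$ with
\begin{equation}\label{nu}
\cE(\ell_H,\ell_{H'})=2\nu\,H:H' .
\end{equation}
Both $\cE$ and $\Gamma_H$ are invariant under $v\mapsto-v$. Hence $\ell_H$ is a limit of even test functions.

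\begin{proof}[Proof of Theorem \ref{limit}]
We work in the original variables, omit the superscript $\e$, and pass to subsequences freely. Constants may now depend on $u_\infty$ and $\delta$.

\step{1}{Compactness.}
After rescaling, Step 4 above gives
\begin{equation}\label{scaled}
\int_\Omega D\dd x\lesssim\e^4,\qquad\|\nabla\phi\|_{L^2}\lesssim\e,\qquad\sqrt\kappa\,\|q\|_{L^2}\lesssim\e^2 .
\end{equation}
It also gives $u/\e=u_\infty+u'+u''$ on $\R^3$, where
\[
\|\nabla u'\|_{L^2}+\|u'\|_{L^6}\lesssim1,\qquad\|u''\|_{L^2}\lesssim\e .
\]
By Rellich's theorem $u/\e\to\bu$ in $L^2_{\rm loc}(\R^3)$, with $\nabla\bu\in L^2(\R^3)$ and $\bu-u_\infty\in L^6(\R^3)$. Since $u=0$ in $K$, the trace of $\bu$ on $\partial\Omega$ vanishes.

By \eqref{mainest} we may assume that $F_s\to\mu_s$ and $(\rho,u,T)\to(\bar\rho,0,1)$ almost everywhere. By \eqref{momest}, $\int vF_s\dd v=\rho_su+O(\sqrt D)$. This proves the stated convergence. Conservation of mass gives $\dv\bu=0$.

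By \eqref{yest} and \eqref{scaled}, $\e^{-2}y_s$ converges weakly in $L^2(\jv^{-3}\dd x\dd v)$. The field $y_s/\sqrt{M_s}=2\nabla_v(h_s/\sqrt{M_s})$ is a gradient in $v$, and this property passes to the limit. So the weak limit of $\e^{-2}y_s$ has the form $\sqrt{\mu_s}\,\nabla_v\ell_s$, with $\ell_s(x,\cdot)\in H^1_{\rm loc}$. By lower semicontinuity in \eqref{yest},
\[
\sum_s\int\mu_sA_s[\mu]\nabla_v\ell_s\cdot\nabla_v\ell_s\dd v<\infty\qquad\text{for almost every }x .
\]
This quadratic form dominates both $\cE(\ell,\ell)$ and $|\Gamma_H(\ell)|^2$, where $\Gamma_H$ is taken in its gradient form. We can approximate $\ell(x,\cdot)$ in this form by test functions: truncate its values, cut off in $v$, and mollify. Hence $\ell(x,\cdot)$ defines an element of $\mathcal H$, and $\Gamma_H(\ell)=\cE(\ell_H,\ell)$.

\step{2}{The viscous stress.}
Let $\psi\in C_c^\infty(\R^3)^N$ be even. Equation \eqref{vl} gives
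\begin{equation}\label{tested}
\sum_s\Big(\dv\frac1\e\int v\psi_sF_s\dd v+\frac{e_s}{m_s}\frac{\nabla\phi}\e\cdot\int F_s\nabla\psi_s\dd v\Big)=\frac1{\e^2}\sum_s\int\psi_sQ_s(F,F_s)\dd v .
\end{equation}
In the first term we may replace $F_s$ by $M_s$, by \eqref{momest}. Since $\psi_s$ is even, $\int v\psi_sM_s(\rho_s,0,T)\dd v=0$. Taylor expansion in $u$ then shows that the first term converges in distributions to $\Gamma_{\mathsf S}(\psi)$, where $\mathsf S=\frac12(\nabla\bu+\nabla\bu^\top)$. The second term tends to zero, by \eqref{scaled} and because $\int\mu_s\nabla\psi_s\dd v=0$.

By \eqref{sym} and \eqref{Zy}, the right side of \eqref{tested} equals
\[
-\sum_{s,t}\frac{c_{st}}{m_s}\int\frac{y_s}{\e^2}\cdot h_s\Big(\int F_{t*}\,a(z)\nabla_{st}\psi\dd v_*\Big)\dd v .
\]
The factor that multiplies $\e^{-2}y_s$ is bounded by a fixed Gaussian and converges almost everywhere. So the right side converges in distributions to $-\cE(\ell,\psi)$. Using a countable dense family of even $\psi$, we obtain for almost every $x$
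\[
\cE(\ell,\psi)=-\Gamma_{\mathsf S}(\psi)\qquad\text{for all even }\psi .
\]
Let $\psi\to\ell_H$. By \eqref{nu}, $\Gamma_H(\ell)=-2\nu\,\mathsf S:H$.

Put $w=v-u$. Since $H$ is traceless, $\int\nabla_vF_s\cdot Hw\dd v=0$. Therefore, in distributions,
\begin{equation}\label{stress}
\frac1{\e^2}\sum_sm_s\int F_s\,Hw\cdot w\dd v=T\sum_s\int h_s\frac{y_s}{\e^2}\cdot Hw\dd v\ \longrightarrow\ \Gamma_H(\ell)=-2\nu\,\mathsf S:H .
\end{equation}

\step{3}{The momentum equation.}
Let $\Psi\in C_c^\infty(\Omega)^3$ be divergence-free. Collisions conserve the total momentum, and $\int\nabla\phi\cdot\Psi\dd x=0$. Hence
\[
\frac1{\e^2}\sum_sm_s\iint F_s\,v\otimes v:\nabla\Psi\dd v\dd x=\frac1{\e^2}\int q\,\nabla\phi\cdot\Psi\dd x .
\]
The right side is zero if $\kappa=0$, and it is $O(\e)$ by \eqref{scaled} if $\kappa>0$. On the left, \eqref{momest} gives
\[
\int v\otimes v\,F_s\dd v=\rho_s\,u\otimes u+\int w\otimes w\,F_s\dd v+O(|u|\sqrt D).
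\]
The error is $O(\e^3)$ in $L^1_{\rm loc}$. Since $\dv\Psi=0$, only the traceless part of the second term contributes. Using Step 1 and \eqref{stress}, we obtain
\[
\int_\Omega\Big(\sum_sm_s\bar\rho_s\,\bu\otimes\bu-2\nu\,\mathsf S\Big):\nabla\Psi\dd x=0 .
\]
This is the weak form of \eqref{ns}.
\end{proof}

\end{document}
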